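\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \endproof
{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\begin{document}
\title{On Exponential Sums with Frequencies in Convex Position}
\author{Claude}
\date{Autonomous unpublished manuscript}
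\maketitle

\begin{abstract}
Let $A \subset \Z^n$ be the set of vertices of a convex polytope. We
show that for $2<p<2n/(n-1)$ the $L_p$ and $L_2$ norms are equivalent
on trigonometric polynomials with frequencies in $A$, with a constant
that depends only on $n$ and $p$. This follows from an $\ell_2$
decoupling inequality for the Macbeath regions of an arbitrary convex
set. The inequality requires neither smoothness nor curvature, and it
has no loss in the scale or in the number of pieces. We apply it to
general convex hypersurfaces and to periodic Strichartz estimates.
\end{abstract}

\section{Introduction}
A classical problem in Fourier analysis is to relate the geometry of a
set $A \subset \Z^n$ to the size of the sums
$$
f(x)=\sum_{\xi \in A} a_\xi e(\xi \cdot x), \qquad e(t)=e^{2\pi i t}.
$$
For $p>2$, $A$ is called a $\Lambda(p)$ set with constant $C$ if every
such sum satisfies $\|f\|_{L_p(\T^n)} \leq C\|f\|_{L_2(\T^n)}$
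\cite{Rud}. We are interested in sets in {\it convex position}, that
is, sets in which no point belongs to the convex hull of the others.

In the plane, a nonzero vector is a difference of two points of such a
set in at most two ways. Hence $A$ is a $\Lambda(4)$ set with an
absolute constant; this is Zygmund's argument for lattice points on a
circle \cite{Zyg}. For $n \geq 3$ counting is no longer enough, and the
main tool is decoupling. The following theorem of Bourgain and Demeter
was first proved for $p \leq 2n/(n-1)$ by Bourgain \cite{Bou}.

\begin{Theorem} \label{thm:BD} \cite{BD}
Let $S \subset \R^n$ be a compact $C^2$ hypersurface with a positive
definite second fundamental form, and let $\Theta$ be the standard
cover of its $\delta$-neighborhood by
$\delta^{1/2} \times \cdots \times \delta^{1/2} \times \delta$ boxes.
If $f_\theta$ has spectrum in $\theta$, then for
$2 \leq p \leq 2(n+1)/(n-1)$ and $\eps>0$,
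$$
\Big\|\sum_{\theta} f_\theta\Big\|_p \leq C(S,p,\eps)\,\delta^{-\eps}
\Big(\sum_\theta \|f_\theta\|_p^2\Big)^{1/2}.
$$
\end{Theorem}

The factor $\delta^{-\eps}$ was recently removed at subcritical
exponents \cite{Loss}, with constants that still depend on curvature
bounds. Less is known without curvature. In the plane, Roy \cite{Roy}
answered a question of Thiele by proving an $L_6$ decoupling inequality
with a loss of $\delta^{-\eps}$, uniformly over convex curves. Cushman,
Demeter and Wu \cite{CDW} bounded the three-fold additive energy of a
set $A$ on a strictly convex curve by $C_\eps|A|^{3+\eps}$. In $\R^3$,
Jing and Wu \cite{JW} obtained a bound with a similar loss for the
additive energy of sets on algebraic surfaces. To the best of our
knowledge, the following has remained open in every dimension
$n \geq 3$.

\begin{Question} \label{qu:main}
Is there some $p>2$ for which all the sets in convex position in $\Z^n$
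are $\Lambda(p)$ sets with a common constant? More generally, does
convexity alone imply decoupling without a loss?
\end{Question}

\begin{Example} \label{ex:parab}
{\rm Let $A=\{(k,|k|^2) : k \in \{1,...,L\}^{n-1}\}$ and $a_\xi=1$.
Then $|f| \geq L^{n-1}/2$ on a box of measure $cL^{-(n+1)}$, while
$\|f\|_2=L^{(n-1)/2}$. Thus the exponent in Question \ref{qu:main} has
to satisfy $p \leq 2+4/(n-1)$.}
\end{Example}

We answer both parts of the question in the affirmative.

\medskip
\noindent{\bf Theorem A.} {\it For every $n \geq 2$ and
$2<p<2+2/(n-1)$ there is a constant $C(n,p)$ such that for every finite
$A \subset \Z^n$ in convex position and all scalars $a_\xi$,
$$
\Big\|\sum_{\xi \in A} a_\xi e(\xi \cdot x)\Big\|_{L_p(\T^n)}
\leq C(n,p) \Big(\sum_{\xi \in A} |a_\xi|^2\Big)^{1/2}.
$$}

To state the decoupling inequality we need a substitute for the boxes
of Theorem \ref{thm:BD}.

\begin{Definition}
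Let $\Omega \subset \R^n$ be open and convex. For $z,z' \in \Omega$ set
$$
d_\Omega(z,z')=\sup_\ell \Big|\log \frac{\ell(z)}{\ell(z')}\Big|,
\qquad M(z)=\{u : z \pm u \in \overline\Omega\},
$$
where $\ell$ ranges over the affine functions that are positive on
$\Omega$. A finite family of nonempty compact subsets of $\Omega$ is
$R$-regular if each of them has $d_\Omega$-diameter at most $R$, and
every $d_\Omega$-ball of radius $1$ meets at most $R$ of them.
\end{Definition}

The pseudometric $d_\Omega$ is Thompson's metric \cite{Tho}, and its
balls are comparable to dilates of the Macbeath regions $z+M(z)$
\cite{Mac}. For a half-line, the dyadic intervals are regular. For a
Euclidean ball one may take boxes as in Theorem \ref{thm:BD}, at all
dyadic depths $\delta$ simultaneously. For symmetric cones,
decompositions of this kind were studied in \cite{BBGR}.

\medskip
\noindent{\bf Theorem B.} {\it Let $n \geq 2$, $2 \leq p<2n/(n-1)$ and
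$R \geq 1$. If $\Theta$ is an $R$-regular family in an open convex
subset of $\R^n$, and $f_\theta \in L_p(\R^n)$ has spectrum in
$\theta$, then
\begin{equation} \label{eq:dec}
\Big\|\sum_{\theta \in \Theta} f_\theta\Big\|_p \leq C(n,p,R)
\Big(\sum_{\theta \in \Theta} \|f_\theta\|_p^2\Big)^{1/2}.
\end{equation}}

In particular, all convex hypersurfaces decouple with the same
constant.

\medskip
\noindent{\bf Theorem C.} {\it Let $K \subset \R^n$ be a convex body,
let $\delta>0$ and let $\Omega$ be the open $2\delta$-neighborhood of
$K$. Choose a maximal set of points $z$ in the closed
$\delta$-neighborhood of $\partial K$ whose mutual $d_\Omega$-distances
are at least $1/4$. The sets $z+\frac12 M(z)$ cover that neighborhood
and lie within $3\delta$ of $\partial K$. For $2 \leq p<2n/(n-1)$ they
satisfy \eqref{eq:dec} with a constant that depends only on $n$ and
$p$.}
\medskip

By Example \ref{ex:parab}, our bound on $p-2$ is within a factor of $2$
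of the best possible one, in every dimension. We expect that Theorem B
holds for every $p<2(n+1)/(n-1)$, but we do not prove this.

The proof uses the dichotomy of Bourgain and Guth \cite{BG} between
transversal normals and normals that lie close to a hyperplane,
together with an induction on the dimension as in \cite{Bou}. That
scheme normally costs a constant at every scale. We apply it only once,
to a decomposition that depends on the sum being estimated. The sizes
of the terms define a measure on $\Theta$, and we group the terms into
{\it cells}. Each cell carries a cone of normals, and every hyperplane
meets the cones of only a small part of the measure. On that part, the
induction hypothesis and H\"{o}lder's inequality gain a factor of
$1/2$.

Two more ingredients are needed. The first is a multilinear restriction
estimate without a loss for Lipschitz graphs, which handles transversal
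cells (Section \ref{sec:multi}). The second is a local form of Theorem
B, which is carried through the induction and allows the hyperplane to
vary from point to point (Section \ref{sec:main}). Theorems A and C are
deduced in Section \ref{sec:appl}.

\section{Preliminary Results}
We write $c,C$ for positive constants that may differ between
occurrences. They depend only on $n$, on the exponents and on the
parameters $R$ and $B$; any other dependence is shown by a subscript.
The Euclidean norm is denoted by $|\cdot|$, and $p'=p/(p-1)$. The
spectrum of a function is the support of its Fourier transform.
Hyperplanes pass through the origin, and a cone is a set that is
invariant under positive dilations. When $n=1$ we read $n/(n-1)$ as
$\infty$.

\begin{Lemma} \label{lem:metric}
Let $\Omega \subset \R^n$ be open and convex, let $d=d_\Omega$,
$z,z' \in \Omega$ and $r,s>0$.
\begin{description}
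\item{1.} $d(z,z') \leq r$ if and only if both $z'+\frac{z'-z}{e^r-1}$
and $z+\frac{z-z'}{e^r-1}$ belong to $\overline\Omega$.
\item{2.} $z+(1-e^{-r})M(z) \subset \{d(z,\cdot) \leq r\} \subset
z+(e^r-1)M(z)$, and $M(z') \subset e^{d(z,z')}M(z)$.
\item{3.} A ball of radius $r$ contains at most $C_{r,s}$ points whose
mutual distances are at least $s$.
\end{description}
\end{Lemma}

\proof A point belongs to $\overline\Omega$ exactly when every $\ell$
in the definition of $d$ is nonnegative at it. This gives (1), and
shows that $u \in M(z)$ if and only if
$|\ell(z+u)-\ell(z)| \leq \ell(z)$ for all such $\ell$, which gives
(2). By (2), points as in (3) are bounded and separated in the seminorm
whose unit ball is $M(z)$, where $z$ is the center. Thus (3) follows by
comparing volumes.
\endproof

We will use the following two known facts.

\begin{Theorem} \label{thm:LW} \cite{LW,Fin}
Let $n \geq 2$ and let $F_1,...,F_n \geq 0$ be functions of $n$
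independent random variables, where $F_i$ does not depend on the $i$-th
variable. Then
$\E \prod_i F_i^{1/(n-1)} \leq \prod_i (\E F_i)^{1/(n-1)}$.
\end{Theorem}

\begin{Theorem} \label{thm:HW} \cite{HW}
Let $\eta>0$ and let $\sigma$ be a finitely supported measure on $\R^n$
of mass at most $1$. There is a set of at most $C_\eta$ points that
meets every wedge $\{v : a \cdot v>0>b \cdot v\}$ of measure larger
than $\eta$.
\end{Theorem}

The next lemma is a variant of the test set lemma from geometric range
searching \cite{Mat}.

\begin{Lemma} \label{lem:test}
Let $n \geq 2$ and let $\eta,\sigma$ be as above. There is a family
$\cH$ of at most $C_\eta$ hyperplanes, including the coordinate ones,
with the following property. For every hyperplane $H$ there are
$H_1,...,H_n \in \cH$ such that the components of
$\R^n \setminus \bigcup_k H_k$ which meet $H$ have total
$\sigma$-measure at most $\eta$.
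\end{Lemma}

\proof Apply Theorem \ref{thm:HW} with $\eta/n^2$, and add the standard
basis to the resulting set $Y$. Let $\cH$ consist of the hyperplanes
spanned by elements of $Y$. If $H=a^\perp$, then $a$ belongs to the
pointed polyhedral cone of all $b$ such that, for $y \in Y$,
$b \cdot y \geq 0$ when $a \cdot y \geq 0$ and $b \cdot y \leq 0$ when
$a \cdot y \leq 0$. Hence $a=a_1+\cdots+a_n$, where the $a_k$ are
nonzero vectors on extreme rays of that cone, and
$H_k=a_k^\perp \in \cH$. The wedges $\{a_k \cdot v>0>a_l \cdot v\}$
miss $Y$, so their union has measure at most $\eta$. Every component
that meets $H$ is contained in one of them.
\endproof

\begin{Definition}
Cones $\Delta_1,...,\Delta_n \subset \R^n \setminus \{0\}$ are
$\eps$-transversal if some invertible linear map sends each $\Delta_i$
into $\{v : |v-v_ie_i| \leq \eps v_i\}$.
\end{Definition}

\begin{Lemma} \label{lem:trans}
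For $n \geq 2$ and $0<\eps<1$ there is $\eta_0=\eta_0(n,\eps)>0$ with
the following property. Let $\sigma$ be a probability measure on a
finite family of nonempty convex cones in $\R^n \setminus \{0\}$, and
assume that every hyperplane meets cones of total measure at most
$\eta_0$. Then $n$ independent samples from $\sigma$ are
$\eps$-transversal with probability at least $\eta_0$.
\end{Lemma}

\proof Select a vector $v$ in each cone. We first put these vectors in
Forster's position \cite{For}. By compactness there is $s>0$ such that
$\sigma(|v \cdot a|<s) \leq \eta_0$ for every unit vector $a$. If
$\det S=1$, then $|Sv| \geq \|S\|^{1-n}|v|$, and
$|Sv| \geq \|S\|\,|v \cdot a|$ for a top singular vector $a$. So
$\int \log|Sv|\,d\sigma-(1-n\eta_0)\log\|S\|$ is bounded from below.
When $\eta_0<1/n$, the integral therefore attains its minimum on
$SL_n(\R)$. Apply the minimizer and normalize the vectors. The first
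order condition is that $\int (v \cdot a)^2 d\sigma=1/n$ for every unit
vector $a$, and hence $\sigma((v \cdot a)^2 \geq 1/2n) \geq 1/2n$.

It follows that with probability at least $(2n)^{-n}$, each sampled
vector is at distance at least $(2n)^{-1/2}$ from the span of the
previous ones. In that case, the map that sends them to $e_1,...,e_n$
has norm at most $C$.

A random hyperplane separates two vectors at an angle $\vartheta$ with
probability $\vartheta/\pi$. Thus the cones of angular diameter larger
than $\vartheta$ have measure at most $\pi\eta_0/\vartheta$. Take
$\vartheta=c\eps$, and then take $\eta_0$ so small that
$(2n)^{-n}-n\pi\eta_0/\vartheta \geq \eta_0$.
\endproof

\section{A multilinear estimate for Lipschitz graphs} \label{sec:multi}

\begin{Definition}
A finite family $\Theta$ of compact subsets of $\R^n$ is
$(\eps,B)$-layered in the direction $i$ if there are integers
$j(\theta)$ and an $\eps$-Lipschitz function $\Gamma$ on $\R^n$, which
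does not depend on $\xi_i$, such that
$$
|\xi_i-\Gamma(\xi)| \leq B2^{j(\theta)} \ \ \text{for } \xi \in \theta,
\qquad
{\rm dist}(\theta,\theta')>2^{j(\theta)} \ \ \text{for }
\theta' \neq \theta.
$$
\end{Definition}

The aim of this section is to prove the following.

\begin{Theorem} \label{thm:multi}
Let $n \geq 1$, $2<p<2n/(n-1)$ and $B \geq 1$. There is $0<\eps<1/2$
with the following property. For $1 \leq i \leq n$ let $\Theta_i$ be
$(\eps,B)$-layered in the direction $i$. Then there are probability
densities $\nu_\theta$ such that, whenever $f_\theta \in L_p(\R^n)$ has
spectrum in $\theta$, the functions
$$
f_i=\sum_{\theta \in \Theta_i} f_\theta, \qquad
I=\sum_{i=1}^n \sum_{\theta \in \Theta_i} |f_\theta|^2 * \nu_\theta
$$
satisfy, for every $\delta>0$,
$$
\int \big(\min_i |f_i|-C_\delta I^{1/2}\big)_+^p \leq
\delta^p \sum_i \|f_i\|_p^p.
$$
\end{Theorem}

The multilinear restriction estimates of \cite{BCT,Tao} require
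smoothness, and Guth's Kakeya estimate for Lipschitz curves
\cite{Guth} loses a small power of the scale. Theorem \ref{thm:local}
below, on which the proof rests, is a quantitative relative of the
absolute continuity theorem of De Philippis and Rindler \cite{DPR}; see
\cite{BO} for a quantitative result in the plane. The idea of
controlling the part of a martingale that oscillates in one direction
by a Fourier multiplier goes back to M\"{u}ller \cite{Mul}.

Fix an even probability density on $\R$ that is comparable to
$(1+|t|)^{-n-3}$ and has spectrum in $[-1/n,1/n]$. One is obtained by
convolving $(1+|t|)^{-n-3}$ with a suitable nonnegative Schwartz
function. Let $\psi$ be its $n$-fold tensor power and set
$\psi_j=2^{jn}\psi(2^j \cdot)$. For a dyadic cube $Q$ of side $2^{-j}$
and center $x_Q$, put
$$
\psi_Q=\psi_j(\cdot-x_Q), \qquad \av{u}_Q=\int u\psi_Q.
$$
The following facts are immediate from the size of $\psi$. If $Q'$ is
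the parent of $Q$ then $\psi_Q \leq C\psi_{Q'}$. If $Q \subset Q_0$
then $\psi_Q \leq C\psi_{Q_0}$ outside $3Q_0$. For $u \geq 0$ one has
$\av{u}_Q \leq C\inf_Q \mathcal{M}u$, where $\mathcal{M}$ is the
Hardy--Littlewood maximal operator.

Let $(Y_j)_{j \in \Z}$ be independent random vectors with densities
$\psi_j$, and let $\phi_j$ be the density of $\sum_{l \geq j} Y_l$. It
is even, its spectrum lies in $\{|\xi| \leq 2^j\}$, and
$\phi_j \geq c\psi_j$. For $x \in \R^n$ set
$$
X_j=x+\sum_{l \geq j} Y_l,
$$
and fix $C_0$ for which $Pr(|X_j-x|>C_02^{-j}) \leq 1/4$. Under the
measure $dx \otimes Pr$, each $X_j$ is distributed according to the
Lebesgue measure and is independent of the sequence $(Y_l)$. Thus, from
any starting index, $X_{j+1}=X_j-Y_j$ is a random walk and
$v*\phi_j(X_j)$ is a martingale.

\begin{Lemma} \label{lem:step}
Let $n \geq 2$ and $0<\eps<1/2$. Assume that $v_i \geq 0$,
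$\|v_i\|_1 \leq 1$ and that $v_i$ has spectrum in
$\{|\xi_i| \leq \eps|\xi|+B\}$. For $t>0$, the union of the dyadic
cubes $Q \subset [0,1)^n$ with $\prod_{i=1}^n (1+\av{v_i}_Q)>t$ has
measure at most
$$
C\big(t^{-1/(n-1)}+\eps\log(1/\eps)\big).
$$
\end{Lemma}

\proof Put $a_{i,j}=1+v_i*\phi_j(X_j)$, let $j_0$ be the smallest
integer with $2^{j_0} \geq 1/\eps$ and let $U=[-C_0-1,C_0+1]^n$.
Suppose that $x$ lies in one of our cubes, of side $2^{-j}$ with
$j \geq j_0$. Then with probability at least $1/2$, $X_{j_0} \in U$ and
$\prod_i a_{i,j} \geq ct$. So for these cubes it is enough to bound the
measure of the set on which $X_{j_0} \in U$ and
$\prod_i a_{i,j} \geq ct$ for some $j \geq j_0$.

Let $\bar v_i=\int v_i\,dx_i$, viewed as a function on $\R^n$. For
$j \leq j_0$ the spectrum of $v_i*\phi_j$ lies in
$\{|\xi_i| \leq B+2\}$. By this and by Theorem \ref{thm:LW},
\begin{equation} \label{eq:start}
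v_i*\phi_j \leq C\bar v_i*\phi_j, \qquad
\int_U \prod_i (1+\bar v_i*\phi_j)^{1/(n-1)} \leq C
\qquad (j \leq j_0).
\end{equation}
Denote by $\bar a_{i,j+1}$ the average of $a_{i,j+1}$ over the $i$-th
coordinate of $Y_j$, with $X_j$ and the other coordinates fixed. For
$j \geq j_0$ set
$$
r_{i,j}=\frac{a_{i,j+1}}{\bar a_{i,j+1}}, \qquad
Z_{i,j}=\prod_{l=j_0}^{j-1} r_{i,l}, \qquad
P_{i,j}=\frac{a_{i,j}}{Z_{i,j}}.
$$
The ratio $P_{i,j+1}/P_{i,j}=\bar a_{i,j+1}/a_{i,j}$ has conditional
mean $1$ and does not depend on the $i$-th coordinate of $Y_j$. By
Theorem \ref{thm:LW}, $\prod_i P_{i,j}^{1/(n-1)}$ is a supermartingale.
By \eqref{eq:start} and the maximal inequality, the part of
$\{X_{j_0} \in U\}$ on which $\prod_i P_{i,j}$ ever exceeds $ct$ has
measure at most $Ct^{-1/(n-1)}$.

The same argument applies to the functions $\bar v_i$ with the starting
index $0$, and for them $r_{i,j}=1$. In view of \eqref{eq:start}, this
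takes care of the cubes with $j<j_0$.

It remains to show, for a fixed $i$, that $Z_{i,j}$ reaches $2$ on a
set of measure at most $C\eps\log(1/\eps)$. Let
$D_j=a_{i,j+1}-\bar a_{i,j+1}$ and $V=\sum_{j \geq j_0} D_j^2$, and
note that $|r_{i,j}-1| \leq |D_j|$. Let $\chi$ be smooth and
nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For
$0 \leq s \leq 2$ and $r \geq 0$,
$$
\chi(sr)-\chi(s)-s\chi'(s)(r-1) \leq C\min\{(r-1)^2,1\}.
$$
Sum this along the process until $Z_{i,j} \geq 2$ or
$\sum_{l=j_0}^{j-1} D_l^2>1$. Since $r_{i,j}$ has conditional mean $1$,
the measure in question is at most $C\int \E\min\{V,1\}\,dx$.

Let $\zeta$ be a Schwartz function on $\R$ whose Fourier transform has
compact support and equals $1$ on $[-B-3,B+3]$. Let $k_j$ be the
convolution of $\phi_{j+1}$, in the variable $x_i$, with
$\eps2^j\zeta(\eps2^j \cdot)$. For $j \geq j_0$ one has
$v_i*\phi_{j+1}=v_i*k_j$. Hence $D_j=D_j(v_i)$, where
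$$
D_j(h)=\E_{Y'}\big[h*k_j(X_{j+1})-h*k_j(X_{j+1}+(Y-Y')e_i)\big],
$$
$Y$ is the $i$-th coordinate of $Y_j$ and $Y'$ is an independent copy
of it. With norms taken with respect to $dx \otimes Pr$,
\begin{equation} \label{eq:Dj}
\|D_j(h)\|_s \leq C2^{-j}\|h*\partial_ik_j\|_s \qquad (s=1,2).
\end{equation}
Let $v_i=g+\sum_Q b_Q$ be the Calder\'{o}n--Zygmund decomposition at
height $1/\eps$. Thus $\|g\|_2^2 \leq C/\eps$, $b_Q$ has mean zero and
is supported in $Q$, $\sum \|b_Q\|_1 \leq 2$ and $\sum|Q| \leq \eps$.
Since $\hat k_j$ is bounded and vanishes for $|\xi_i|>C\eps2^j$,
Plancherel's identity gives
$$
\sum_j \|D_j(g)\|_2^2 \leq C\eps^2\|g\|_2^2 \leq C\eps.
$$
Next, $\|\partial_ik_j\|_1 \leq C\eps2^j$ and
$\|\nabla\partial_ik_j\|_1 \leq C\eps4^j$. If $Q$ has side $\lambda$,
then by \eqref{eq:Dj},
$\|D_j(b_Q)\|_1 \leq C\eps\min\{1,2^j\lambda\}\|b_Q\|_1$. The sum of
these bounds over $2^j\lambda \leq \eps^{-2}$ is at most
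$C\eps\log(1/\eps)\|b_Q\|_1$.

For the remaining $j$, observe that $\E|D_j(b_Q)|$ is dominated by the
convolution of $|b_Q|$ with a measure of mass at most $C$ and first
moment at most $C2^{-j}/\eps$. Its integral outside $3Q$ is therefore
at most $C\|b_Q\|_1/(\eps2^j\lambda)$, and the sum of these bounds is
at most $C\eps\|b_Q\|_1$. Finally, $\bigcup 3Q$ has measure at most
$C\eps$, and outside it we use
$$
\min\{V,1\} \leq 2\sum_j D_j(g)^2+2\sum_{j,Q}|D_j(b_Q)|.
$$
Thus $\int \E\min\{V,1\}\,dx \leq C\eps\log(1/\eps)$.
\endproof

The error term in Lemma \ref{lem:step} does not depend on the number of
scales, and so a stopping time argument removes it.

\begin{Theorem} \label{thm:local}
Let $n \geq 1$, $1<q<n/(n-1)$ and $B \geq 1$. There is $0<\eps<1/2$
such that if $Q_0$ is a dyadic cube of side $2^{-k}$, and $u_i \geq 0$
are bounded continuous functions with spectra in
$\{|\xi_i| \leq \eps|\xi|+B2^k\}$, then
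$$
\int_{Q_0} \prod_{i=1}^n u_i^{q/n} \leq
C|Q_0| \prod_{i=1}^n \av{u_i}_{Q_0}^{q/n}.
$$
\end{Theorem}

\proof We may assume that $Q_0=[0,1)^n$ and $\av{u_i}_{Q_0}=1$. The
functions $v_i=u_i\psi_{Q_0}$ have integral $1$ and spectra in
$\{|\xi_i| \leq \eps|\xi|+B+2\}$. If $n=1$ this set is bounded, so
$v_1 \leq C$ and we are done.

Let $n \geq 2$. Splitting the integral at $3Q_0$ shows that
$\av{u_i}_Q \leq C(1+\av{v_i}_Q)$ for $Q \subset Q_0$. For a large
$L$, consider the maximal dyadic cubes $Q \subset Q_0$ with
$\max_i \av{u_i}_Q>L$. They satisfy $\prod_i \av{u_i}_Q \leq CL^n$, and
by the weak type of $\mathcal{M}$ their total measure is at most $C/L$.
By Lemma \ref{lem:step},
\begin{align*}
\sum_Q |Q| \prod_i \av{u_i}_Q^{q/n}
& \leq C\int_0^{CL^n} \min\Big\{\frac1L,\
t^{-\frac{1}{n-1}}+\eps\log\frac1\eps\Big\}\, t^{\frac qn-1}dt \\
& \leq CL^{\frac{q(n-1)}{n}-1}+CL^q\eps\log\frac1\eps.
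\end{align*}
Choose $L$ and then $\eps$ to make this sum, as well as the total
measure, at most $1/2$. Outside the selected cubes $u_i \leq L$, and
each selected cube satisfies the hypothesis of the theorem. Iterating,
the integral is at most $L^q(1+\frac12+\frac14+\cdots)$.
\endproof

\noindent{\bf Proof of Theorem \ref{thm:multi}.} We prove a
good-$\lambda$ inequality in the manner of \cite{BuG}. Fix
$p/2<q<n/(n-1)$, take $\eps$ from Theorem \ref{thm:local} and let
$\nu_\theta=\phi_{j(\theta)}*\phi_{j(\theta)}$. Put $F=\min_i|f_i|^2$
and $U=\sum_i|f_i|^2$, and let $t>0$ and $L>1$. The set $\{F>t\}$ is
covered by the maximal dyadic cubes with $\av{U}_Q>t/L$. These lie in
$\{\mathcal{M}U>ct/L\}$ and satisfy $\av{U}_Q \leq Ct/L$.

Fix such a cube, of side $2^{-k}$. Write $f_i=f_i'+f_i''$, where $f_i'$
collects the terms with $j(\theta)<k$. By the separation of the
spectra, $f_i'$ and $f_i''$ are orthogonal in $L_2(\psi_Q)$, so
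$\av{|f_i'|^2}_Q \leq Ct/L$. The spectrum of $|f_i'|^2$ lies in
$\{|\xi_i| \leq \eps|\xi|+B2^k\}$, and Theorem \ref{thm:local} yields
\begin{equation} \label{eq:shallow}
|\{x \in Q : \min_i|f_i'|^2>t/4\}| \leq CL^{-q}|Q|.
\end{equation}

To treat $f_i''$, fix $i$, let $\tau=4tL^{-q}$, and for $j \geq k$ put
$$
s_j=\sum_{\theta \in \Theta_i,\ j(\theta)=j} |f_\theta|^2*\phi_j(X_j).
$$
Let $\Phi_j$ be the indicator of the event that
$|X_k-x_Q| \leq (C_0+\sqrt n)2^{-k}$ and $s_k+\cdots+s_j \leq \tau$,
and let $w_j(x)=\E\Phi_j$. Since $\Phi_j$ is a function of $X_j$ and
$Y_k,...,Y_{j-1}$, the function $w_j$ is the convolution of $\phi_j$
with an integrable function. Hence, if $j(\theta)=j$, then $f_\theta$
is orthogonal in $L_2(w_j)$ to all the other terms of $f_i$. Denoting
by $F_j$ the sum of the terms with $k \leq j(\theta) \leq j$, we get
$$
\int |F_j|^2w_j=\int |F_{j-1}|^2w_j+\int \E(\Phi_js_j)\,dx.
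$$
The functions $w_j$ decrease with $j$, so for $j$ large enough,
$$
\int |f_i''|^2w_j \leq \int \E\sum_l \Phi_ls_l\,dx \leq C\tau|Q|.
$$
Also, $\E\sum_l s_l \leq I(x)$. Thus $w_j(x) \geq 1/2$ when $x \in Q$
and $I(x) \leq \tau/4$, and
\begin{equation} \label{eq:deep}
|\{x \in Q : |f_i''|^2>t/4, \ I \leq tL^{-q}\}| \leq CL^{-q}|Q|.
\end{equation}
Summing \eqref{eq:shallow} and \eqref{eq:deep} over the cubes,
$$
|\{F>t, \ I \leq tL^{-q}\}| \leq CL^{-q}|\{\mathcal{M}U>ct/L\}|.
$$
Integrate this against $t^{p/2-1}dt$ and apply the maximal theorem in
$L_{p/2}$. It follows that
$$
\int_{\{F \geq 2L^qI\}} F^{p/2} \leq CL^{p/2-q}\sum_i\|f_i\|_p^p,
$$
and it remains to take $L$ large.
\endproof

We will need a version with extra variables. Let $N \geq n$. A
{\it weight} is a function $w \geq 0$ on $\R^N$ with
$\|w\|_{p'} \leq 1$, and we set
$$
\|h\|_w=\sup_{y \in \R^N}\int |h(x+y)|\,w(x)\,dx.
$$
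This seminorm is translation invariant, and $\sup_w\|h\|_w=\|h\|_p$.
From now on, a function on $\R^N$ is said to have spectrum in
$\theta \subset \R^n$ if its spectrum lies in $\theta \times \R^{N-n}$,
and kernels on $\R^n$ act on the first $n$ variables.

\begin{Corollary} \label{cor:multi}
Let $\Theta_1,...,\Theta_n$ be as in Theorem \ref{thm:multi}, let
$f_\theta \in L_p(\R^N)$ have spectrum in $\theta$ and let $w$ be a
weight. Assume that
$$
\|f_i\|_p \leq 1, \quad \|f_\theta\|_p \leq \sqrt{m_\theta}, \quad
\|f_\theta\|_w \leq \beta\sqrt{m_\theta}, \quad
\sum_{\theta \in \Theta_i} m_\theta \leq 1.
$$
Then $\int \min_i|f_i|\,w=o(1)$ as $\beta \to 0$, at a rate that
depends only on $n,p$ and $B$.
\end{Corollary}

\proof Applying Theorem \ref{thm:multi} on almost every slice and
integrating, $\int \min_i|f_i|\,w \leq C_\delta\int I^{1/2}w+n\delta$.
By H\"{o}lder's inequality, for every $y$,
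$$
\int |f_\theta(x+y)|^2w(x)^{2-p'}dx \leq
\|f_\theta\|_w^{2-p'}\|f_\theta\|_p^{p'} \leq \beta^{2-p'}m_\theta.
$$
Hence $(\int I^{1/2}w)^2 \leq \int Iw^{2-p'} \leq n\beta^{2-p'}$.
\endproof

\section{Decomposing regular families} \label{sec:main}
The statement that we prove by induction on $n$ is the following local
form of Theorem B.

\begin{Theorem} \label{thm:main}
Let $N \geq n \geq 1$ and $2<p<2n/(n-1)$. Let $\Theta$ be an
$R$-regular family in an open convex set $\Omega \subset \R^n$, and let
$f_\theta \in L_p(\R^N)$ have spectrum in $\theta$. For every weight
$w$ and every $\delta>0$,
\begin{equation} \label{eq:main}
\Big\|\sum_\theta f_\theta\Big\|_w \leq
C_\delta\Big(\sum_\theta\|f_\theta\|_w^2\Big)^{1/2}
+\delta\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.
\end{equation}
\end{Theorem}

Taking the supremum over $w$ gives \eqref{eq:dec}. The case $p=2$ of
Theorem B follows from Plancherel's identity.

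We begin with two reductions. By part 1 of Lemma \ref{lem:metric},
$\Theta$ remains $R$-regular in the intersection $K$ of $\Omega$ with a
large open ball. By part 3, it is a union of $C$ families in which
distinct members are at $d_K$-distance at least $1$. So we may assume
that $K$ is bounded and that $\Theta$ is separated in this sense.

\begin{Definition}
A $\beta$-configuration consists of $K$, $\Theta$ and $(f_\theta)$ as
above, a weight $w$, and numbers $m_\theta>0$ with
$\sum_\theta m_\theta \leq 1$, such that
$$
\|f_\theta\|_w \leq \beta\sqrt{m_\theta} \ \ \text{for every } \theta,
\qquad
\Big\|\sum_{\theta \in \Theta'}f_\theta\Big\|_p^2 \leq
\sum_{\theta \in \Theta'}m_\theta \ \ \text{for every }
\Theta' \subset \Theta.
$$
Let $\omega(\beta)$ be the supremum of $\int|\sum_\theta f_\theta|\,w$
over all $\beta$-configurations with the given $n,p$ and $R$.
\end{Definition}

The function $\omega$ is nondecreasing and bounded by $1$.

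\begin{Theorem} \label{thm:omega}
If $n=1$, or if Theorem \ref{thm:main} holds in dimension $n-1$, then
$\omega(\beta) \to 0$ as $\beta \to 0$.
\end{Theorem}

\noindent{\bf Proof of Theorem \ref{thm:main}.} By induction and
Theorem \ref{thm:omega}, $\omega(0+)=0$. Let $D \leq |\Theta|^{1/2}$ be
the best constant in \eqref{eq:dec} for the given $\Theta$ and $N$.
Suppose that $\sum\|f_\theta\|_p^2=1$, and discard the zero terms. For
every weight, the functions $f_\theta/D$ form a $(1/D)$-configuration
with $m_\theta=\|f_\theta\|_p^2$. Hence $1 \leq \omega(1/D)$, and so
$D \leq C$.

Given $(f_\theta)$, $w$ and $\beta$, choose $S$ so that the numbers
$$
m_\theta=S^{-2}\big(\beta^{-2}\|f_\theta\|_w^2
+D^2\|f_\theta\|_p^2\big)
$$
sum to $1$. The functions $f_\theta/S$ form a $\beta$-configuration
with every translate of $w$. Thus
$\|\sum f_\theta\|_w \leq \omega(\beta)S$, and \eqref{eq:main} follows
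when $C\omega(\beta) \leq \delta$.
\endproof

The rest of the section is devoted to Theorem \ref{thm:omega}. Fix a
$\beta$-configuration and a point $z_\theta$ in each $\theta$. For
$v,z \in \R^n$ set
$$
\ell_v(z)=\sup_{y \in K} v \cdot (y-z).
$$
This function is affine in $z$ and sublinear in $v$. For a cone $V$,
let $K_V \supset K$ be the interior of
$\{z : \ell_v(z) \geq 0 \text{ for all } v \in V\}$. By Lemma
\ref{lem:metric}, its metric and its Macbeath regions are given by
$$
d_V(z,z')=\sup_{v \in V \setminus \{0\}}
\Big|\log\frac{\ell_v(z)}{\ell_v(z')}\Big|, \qquad
M_V(z)=\{u : |v \cdot u| \leq \ell_v(z) \text{ for } v \in V\}.
$$
We keep the notation $M(z)$ for $K$ itself, which corresponds to
$V=\R^n$.

Let $B=40ne^{2R}$, take $\eps$ from Theorem \ref{thm:multi}, and take
$\eta_0$ from Lemma \ref{lem:trans} if $n \geq 2$.

\begin{Lemma} \label{lem:layer}
Let $\Delta \subset \{v \neq 0 : |v-v_ie_i| \leq \eps v_i\}$ be a
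nonempty cone. If $M_\Delta(z_\theta) \subset 5nM(z_\theta)$ for every
$\theta \in \Theta' \subset \Theta$, then $\Theta'$ is
$(\eps,B)$-layered in the direction $i$.
\end{Lemma}

\proof The function $\rho(z)=\inf_{v \in \Delta}\ell_v(z)/v_i$ has the
form $\Gamma(z)-z_i$, where $\Gamma$ is $\eps$-Lipschitz and does not
depend on $z_i$. For $z \in \theta$ one has
$0<\rho(z) \leq e^R\rho(z_\theta)$. The Euclidean ball of radius
$\rho(z_\theta)/2$ lies in $M_\Delta(z_\theta)$, and hence in
$5ne^RM(z)$. The points of $z+\frac12M(z)$ are at $d_K$-distance less
than $1$ from $z$, so they belong to no other member of $\Theta$. Thus
${\rm dist}(\theta,\theta')>\rho(z_\theta)/(20ne^R)$. Let
$2^{j(\theta)}$ be the largest power of $2$ that does not exceed the
right-hand side.
\endproof

If $n=1$, every $\theta$ satisfies $M_\Delta(z_\theta)=M(z_\theta)$ for
one of the two open half-lines $\Delta$. So $\Theta$ is a union of two
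layered families, and Theorem \ref{thm:omega} follows from Corollary
\ref{cor:multi}. From now on $n \geq 2$, and Theorem \ref{thm:main} is
assumed in dimension $n-1$. Note that $p$ is admissible in that
dimension.

\subsection{The cells}
Suppose that $V$ lies in a hyperplane. Then $K_V$ is a cylinder over an
$(n-1)$-dimensional convex set, so \eqref{eq:main} holds for its
regular families. Consider any finite family of compact subsets of
$K_V$, each of $d_V$-diameter at most $C$. Select a point in each
member, choose a maximal $1$-separated subset of these points, and
attach each member to a nearest chosen point. The unions of the
resulting groups form a $C$-regular family. We refer to this as
{\it grouping by $V$}.

\begin{Lemma} \label{lem:group}
If $V=V_1 \cup \cdots \cup V_k$ and each cone $V_l$ lies in a
hyperplane, then \eqref{eq:main} and \eqref{eq:dec} hold for regular
families in $K_V$, with constants that also depend on $k$.
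\end{Lemma}

\proof Group by $V_1$, then group each group by $V_2$, and so on. Since
$d_V=\max_l d_{V_l}$, each final group has a bounded $d_V$-diameter,
and so it has a bounded number of members. At every stage both
\eqref{eq:main} and \eqref{eq:dec} hold. Composing two stages with the
parameters $\delta_1$ and $\delta_2$ gives \eqref{eq:main} with the
parameter $C\delta_1+C_{\delta_1}\delta_2$, which can be made
arbitrarily small.
\endproof

For each $\theta$, choose $v_{\theta,1},...,v_{\theta,n}$ in the convex
body $P_\theta=\{v : \ell_v(z_\theta) \leq 1\}$ so that the absolute
value of their determinant is maximal. By Cramer's rule, every
$v \in P_\theta$ is a combination of these vectors with coefficients in
$[-1,1]$.

Let $\eta>0$ be a constant that will be fixed in \eqref{eq:eta}. Apply
Lemma \ref{lem:test} to the measure that gives mass $m_\theta/n$ to
each $v_{\theta,j}$, and triangulate the regions of the resulting
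arrangement. This produces at most $C_\eta$ disjoint open simplicial
cones, which we call {\it chambers}. The complement $W$ of their union
is the union of their boundaries, and it contains the hyperplanes of
the arrangement. Lemma \ref{lem:group} applies to $W$ with
$k \leq C_\eta$, and to the boundary of a chamber with $k=n$.

Choose a maximal subset of $\{z_\theta\}$ that is $1/100$-separated in
$d_W$, and call its elements {\it centers}. Attach every $\theta$ to a
center $z$ with $d_W(z,z_\theta) \leq 1/100$.

Fix a center $z$, and write $E=M_W(z)$ and
$|v|_E=\max_{u \in E}v \cdot u$. Since $W$ spans $\R^n$, $E$ is a
symmetric convex body. For $\theta$ attached to $z$ we have
$z_\theta \in z+E/50$. Let $v_\theta$ be one of the vectors
$v_{\theta,j}$ of largest norm $|\cdot|_E$, and put
$\kappa_\theta=|v_\theta|_E$. Then
\begin{equation} \label{eq:kappa}
|v|_E \leq n\kappa_\theta \qquad \text{for } v \in P_\theta.
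\end{equation}

Call $\theta$ {\it inner} if $\kappa_\theta<10$. In that case
$E \subset 10nM(z_\theta)$ by \eqref{eq:kappa}, so
$z_{\theta'}-z_\theta \notin E/(20n)$ for every $\theta' \neq \theta$.
Thus at most $C$ inner sets are attached to each center, and the inner
sets form a $C$-regular family in $K_W$.

To treat the other sets, fix for each center a $1/10$-net of $E$, in
the norm whose unit ball is $E$, with at most $C$ points. For every
$\theta$ that is not inner, select a point $u$ of the net with
$v_\theta \cdot u \geq 0.9\kappa_\theta$. A {\it cell} $G$ is a
nonempty class of all the sets $\theta$ that share $z$ and $u$. Put
$$
m_G=\sum_{\theta \in G}m_\theta, \qquad b_G=z+\frac u2, \qquad
\Delta_G=\{v : \ell_v(b_G)<0\}.
$$
We view $m$ as a measure on the cells. A hyperplane {\it crosses} $G$
if it meets $\Delta_G$, and $n$ cells are {\it transversal} if their
cones are $\eps$-transversal.

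\begin{Lemma} \label{lem:cells}
The cells have the following properties.
\begin{description}
\item{1.} $\Delta_G$ is a convex cone contained in a single chamber
$\Sigma_G$. For $\theta \in G$, $v_\theta \in \Delta_G$ and
$M_{\Delta_G}(z_\theta) \subset 5nM(z_\theta)$.
\item{2.} The set $\cC(H)$ of the cells crossed by a hyperplane $H$
satisfies $m(\cC(H)) \leq n\eta$.
\item{3.} If $\theta \in G$, $\theta' \in G'$ and
$\Sigma_G=\Sigma_{G'}=\Sigma$, then
$d_W(z_\theta,z_{\theta'}) \leq
d_{\partial\Sigma}(z_\theta,z_{\theta'})+\log 3$.
\item{4.} If $G_1,...,G_k \in \cC(H)$ have distinct chambers, and the
points $b_{G_i}$ have $d_{W \cap H}$-diameter at most $1/4$, then
$k \leq 5^n+1$.
\end{description}
\end{Lemma}

\proof For $0 \neq v \in W$ one has $\ell_v(b_G) \geq \ell_v(z)/2>0$.
So the convex cone $\Delta_G$ misses $W$, and it lies in one chamber.
Let $\theta \in G$, $v \in P_\theta$ and $v'=v+2nv_\theta$. By
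\eqref{eq:kappa},
$$
\ell_{v'}(z_\theta) \leq 3n, \qquad |v'|_E \leq 3n\kappa_\theta,
\qquad v' \cdot u \geq 0.8n\kappa_\theta.
$$
Since $\kappa_\theta \geq 10$,
$$
\ell_{v'}(b_G)=\ell_{v'}(z_\theta)+v' \cdot (z_\theta-z)
-\frac{v' \cdot u}{2}
\leq 3n+0.06n\kappa_\theta-0.4n\kappa_\theta<0.
$$
Thus $v' \in \Delta_G$, and the case $v=0$ shows that
$v_\theta \in \Delta_G$. If $y \in M_{\Delta_G}(z_\theta)$, then
$|v \cdot y| \leq |v' \cdot y|+2n|v_\theta \cdot y| \leq 5n$ for every
$v \in P_\theta$. This proves (1).

Let $H_1,...,H_n$ correspond to $H$ as in Lemma \ref{lem:test}. If
$\theta \in G \in \cC(H)$, then $v_\theta$ lies in a component of
$\R^n \setminus \bigcup H_k$ that meets $H$. This gives (2).

For (3), let $r=d_{\partial\Sigma}(z_\theta,z_{\theta'})$. By symmetry,
it is enough to show that
$\ell_v(z_{\theta'}) \leq 3e^r\ell_v(z_\theta)$ for
$v \in W \setminus \overline\Sigma$. After multiplying $v$ by a
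positive number, $v'=v_\theta+v \in \partial\Sigma$. Both $v$ and $v'$
belong to $W$, so
$$
10 \leq |v_\theta|_E \leq |v'|_E+|v|_E \leq
2\ell_{v'}(z_\theta)+2\ell_v(z_\theta) \leq 2+4\ell_v(z_\theta),
$$
and $\ell_v(z_\theta) \geq 2$. Therefore,
\begin{align*}
\ell_v(z_{\theta'}) & =\ell_v(z_\theta)
+v' \cdot (z_\theta-z_{\theta'})
+v_\theta \cdot (z_{\theta'}-z_\theta) \\
& \leq \ell_v(z_\theta)+\ell_{v'}(z_{\theta'})+1
\leq (1+e^r)(1+\ell_v(z_\theta)) \leq 3e^r\ell_v(z_\theta).
\end{align*}

For (4), write $b_i=b_{G_i}$, choose $v_i \in \Delta_{G_i} \cap H$, and
consider the seminorm $\|v\|=\max_i|v \cdot (b_i-b_1)|$. For
$i \geq 2$ we have $v_i \notin \Delta_{G_1}$, so
$$
0 \leq \ell_{v_i}(b_1)=\ell_{v_i}(b_i)+v_i \cdot (b_i-b_1)<\|v_i\|.
$$
We may thus normalize $\|v_i\|=1$. For $2 \leq i<j$, the segment
$[v_i,v_j]$ joins distinct chambers, so it contains some
$v \in W \cap H$. By convexity $\ell_v(b_1) \leq 1$, and then
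$\|v\| \leq (e^{1/4}-1)\ell_v(b_1) \leq 1/2$. Hence
$\|v_i-v_j\| \geq \|v_i-v\| \geq 1/2$, and there are at most $5^n$ such
unit vectors.
\endproof

For a cell $G$ with center $z$, let $G^+$ be the closed $d_W$-ball of
radius $R+2$ about $z$. The sets $G^+$ form a $C$-regular family in
$K_W$. The concentric ball of radius $R+1$ contains all the members of
$G$, lies in $z+CE$, and stays in $G^+$ when $cE$ is added to it.
Passing to coordinates in which $E$ is comparable to a Euclidean ball,
we find a Schwartz function $\varphi_G$ with $\|\varphi_G\|_1 \leq C$,
whose Fourier transform is supported in $G^+$ and equals $1$ near the
members of $G$.

For a family $h=(h_G)$ of functions in $L_p(\R^N)$ define
$$
\cT h=\sum_G \sqrt{m_G}\,\varphi_G*h_G, \qquad
\|h\|=\Big(\sum_G m_G\|h_G\|_p^p\Big)^{1/p}.
$$
If $\cS$ is a set of cells, $1_\cS h$ is obtained from $h$ by setting
$h_G=0$ for $G \notin \cS$.

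\begin{Lemma} \label{lem:narrow}
There is a constant $C_1$, which does not depend on $\eta$, such that
for every hyperplane $H$ and every $h$,
$$
\|\cT(1_{\cC(H)}h)\|_p \leq C_1\eta^{1/2-1/p}\|h\|.
$$
\end{Lemma}

\proof Group the sets $G^+$, $G \in \cC(H)$, by $W \cap H$. Since
$b_G \in G^+$, the points $b_G$ of one group can be divided into $C$
sets of $d_{W \cap H}$-diameter at most $1/4$. By part 4 of Lemma
\ref{lem:cells}, a group involves at most $C$ chambers. By part 3, the
sets $G^+$ with a given chamber $\Sigma$ form a $C$-regular family in
$K_{\partial\Sigma}$.

Apply \eqref{eq:dec} to the groups, the triangle inequality to the
chambers in each group, and Lemma \ref{lem:group} with $k=n$ inside
each chamber. None of these constants involves $\eta$, and we obtain
$$
\|\cT(1_{\cC(H)}h)\|_p \leq
C\Big(\sum_{G \in \cC(H)}m_G\|h_G\|_p^2\Big)^{1/2}
\leq C\,m(\cC(H))^{1/2-1/p}\|h\|.
$$
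The claim follows from part 2 of Lemma \ref{lem:cells}.
\endproof

Set $\eta_1=\eta_0/(4n)$, and fix $\eta$ by
\begin{equation} \label{eq:eta}
C_1\eta^{1/2-1/p}=\eta_1/2.
\end{equation}
Thus $\eta$ depends only on $n,p$ and $R$. By Lemma \ref{lem:group}
for $W$, for every weight $w'$ and every $\delta>0$,
\begin{equation} \label{eq:T}
\|\cT h\|_p \leq C\|h\|, \qquad
\|\cT h\|_{w'} \leq C_\delta\max_G\|h_G\|_{w'}+\delta\|h\|.
\end{equation}

Next we show that a set of cells with few transversal tuples is
essentially contained in one of a bounded number of sets on which $\cT$
has a small norm. The use of duality here follows the work of Alon and
Kalai on hyperplane transversals \cite{AK}.

\begin{Lemma} \label{lem:sets}
For $0<\tau<1$ there are sets of cells $\cS_1,...,\cS_J$, with
$J=C_\tau$, such that
\begin{description}
\item{1.} $\|\cT(1_{\cS_j}h)\|_p \leq \frac12\|h\|$ for every $j$ and
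$h$.
\item{2.} If the transversal tuples in a set of cells $\cA$ have
$m^{\otimes n}$-measure less than $\eta_0\tau^n$, then
$m(\cA \setminus \cS_j) \leq \tau$ for some $j$.
\end{description}
\end{Lemma}

\proof Place the mass $m_G$ at a point of $\Delta_G$, and let $\cH$ be
given by Lemma \ref{lem:test} with the parameter $\eta_0\tau/2$. For a
probability measure $\nu$ on $\cH$ set
$$
c_\nu(G)=\nu\{H : G \in \cC(H)\}, \qquad
\cS_\nu=\{G : c_\nu(G) \geq \eta_1\}.
$$
These sets belong to the algebra generated by the sets $\cC(H)$,
$H \in \cH$, so there are at most $C_\tau$ of them. We have
$1_{\cS_\nu}h=\int 1_{\cC(H)}(1_{\cS_\nu}h/c_\nu)\,d\nu(H)$, and (1)
follows from Lemma \ref{lem:narrow} and \eqref{eq:eta}.

For (2) we may assume that $m(\cA)>\tau$. Let $\sigma \leq m/\tau$ be a
probability measure on $\cA$. By Lemma \ref{lem:trans}, there is a
hyperplane with $\sigma(\cC(H))>\eta_0$. Let $H_1,...,H_n \in \cH$
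correspond to it. The cells that are crossed by $H$ and by no $H_k$
have $m$-measure at most $\eta_0\tau/2$, so
$\sigma(\cC(H_k)) \geq 2\eta_1$ for some $k$.

By the minimax theorem, there is a single $\nu$ with
$\int c_\nu\,d\sigma \geq 2\eta_1$ for all such $\sigma$. If
$m(\cA \setminus \cS_\nu)>\tau$, the normalized restriction of $m$ to
$\cA \setminus \cS_\nu$ would violate this.
\endproof

\subsection{Localization}
\noindent{\bf Proof of Theorem \ref{thm:omega}.} Fix $0<\delta<1$. The
parameters $\gamma_1,T,k,\tau,\gamma$ below are chosen in this order.
They depend only on $\delta,n,p$ and $R$, and $\beta$ is assumed to be
small in terms of all of them. Put
$$
\mu=w^{p'}, \qquad g_G=m_G^{-1/2}\sum_{\theta \in G}f_\theta.
$$
Then $\int\mu \leq 1$ and $\|g_G\|_p \leq 1$, and $\cT g$ is the sum of
the terms that are not inner. Applying Lemma \ref{lem:group} to the
inner terms,
\begin{equation} \label{eq:inner}
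\int\Big|\sum_\theta f_\theta\Big|\,w \leq
C_\delta\beta+\delta+\int|\cT g|\,w.
\end{equation}

\noindent{\it Step 1: truncation.} We keep only the part of $g_G$ on
which $|g_G|^p$ is comparable to one of a few translates of $\mu$.
Choose $\gamma_1$ with $C_\delta\gamma_1 \leq \delta$, where $C_\delta$
is the constant in \eqref{eq:T}. Choose $T \geq 1$ with
$T^{-1/p} \leq \gamma_1/4$, and an integer $k \geq (2/\gamma_1)^p$. We
claim that there are disjoint sets $B_{G,1},...,B_{G,k}$, possibly
empty, and vectors $y_{G,l}$, such that
\begin{equation} \label{eq:comp}
T^{-1}\mu(x) \leq |g_G(x+y_{G,l})|^p \leq T\mu(x)
\qquad \text{when } x+y_{G,l} \in B_{G,l},
\end{equation}
and the restriction $h_G$ of $g_G$ to $\bigcup_l B_{G,l}$ satisfies
$\|g_G-h_G\|_w \leq \gamma_1$.

Indeed, select the sets one by one, and let $g'$ be the part of $g_G$
outside those already chosen. Suppose that
$\int|g'(x+y)|w(x)dx>\gamma_1$ for some $y$. The points where
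$|g'(x+y)|^p<\mu(x)/T$ contribute at most $T^{-1/p}$ to this integral,
and those where $|g'(x+y)|^p>T\mu(x)$ contribute at most $T^{-1/p'}$.
The remaining points $x+y$ with $g'(x+y) \neq 0$ form the next set, and
on it $g_G$ has $L_p$ norm at least $\gamma_1/2$. So the process stops
after at most $k$ steps. By \eqref{eq:T},
\begin{equation} \label{eq:trunc}
\int|\cT(g-h)|\,w \leq 2\delta.
\end{equation}

If $\|h_G\|_p \geq \delta$, consider the weight
$w'=(|h_G|/\|h_G\|_p)^{p-1}$. By \eqref{eq:comp},
$w' \leq \delta^{1-p}T\sum_l w(\cdot-y_{G,l})$. Hence the functions
$m_G^{-1/2}f_\theta$, $\theta \in G$, the numbers $m_\theta/m_G$ and
the weight $w'$ form a $(\delta^{1-p}Tk\beta)$-configuration. Since
$\|h_G\|_p=\int|g_G|w'$, it follows that
\begin{equation} \label{eq:hnorm}
\|h\| \leq \max_G\|h_G\|_p \leq \delta+\omega(\delta^{1-p}Tk\beta).
\end{equation}

\noindent{\it Step 2: active cells.} Choose $\tau$ with
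$C(3Tk\tau)^{1/p} \leq \delta$, where $C$ is the constant in
\eqref{eq:T}, and take $\cS_1,...,\cS_J$ from Lemma \ref{lem:sets}. Let
$0<\gamma<1$, to be specified in Step 4. Start with the sets of cells
$$
\cA(x)=\{G : x+y_{G,l} \in B_{G,l} \text{ for some } l\}.
$$
We enlarge them so that for every $y$,
\begin{equation} \label{eq:sat}
\int m\big(\cA(x+y) \setminus \cA(x)\big)
\min\{\mu(x),\mu(x+y)\}\,dx \leq 2\gamma.
\end{equation}
If this fails for some $y$, replace $\cA(x)$ by $\cA(x) \cup \cA(x+y)$
at all points with $\mu(x+y) \geq \gamma\mu(x)$. This increases
$\int m(\cA(x))\mu(x)dx$ by at least $\gamma$, so it happens at most
$1/\gamma$ times.

At the end there are sets $\Xi_G$ of at most $k'=C_{\delta,\gamma}$
vectors such that
\begin{equation} \label{eq:active}
\mu(x) \leq k'\max_{y \in \Xi_G}|g_G(x+y)|^p
\qquad \text{when } G \in \cA(x).
\end{equation}
This holds initially by \eqref{eq:comp}, and each enlargement
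multiplies $k'$ by at most $2/\gamma$.

Let $G_1,...,G_n$ be transversal. By Lemma \ref{lem:cells} and Lemma
\ref{lem:layer}, after a volume preserving linear change of variables,
$G_i$ is $(\eps,B)$-layered in the direction $i$. So Corollary
\ref{cor:multi} applies to arbitrary translates of
$g_{G_1},...,g_{G_n}$. Since $\mu=\mu^{1/p}w$, \eqref{eq:active} gives
$$
\int_{\{G_1,...,G_n \in \cA(x)\}}\mu \leq
k'\sum_{y_i \in \Xi_{G_i}}\int\min_i|g_{G_i}(x+y_i)|\,w(x)\,dx
\leq (k')^{n+1}o(1).
$$
Integrate this over the transversal tuples with respect to
$m^{\otimes n}$, and use Markov's inequality and part 2 of Lemma
\ref{lem:sets}. Writing $a_j(x)=m(\cA(x) \setminus \cS_j)$, we find
that for small $\beta$,
\begin{equation} \label{eq:broad}
\int_{\{\min_j a_j>\tau\}}\mu \leq \tau.
\end{equation}

\noindent{\it Step 3: labels.} By averaging, there is
$t \in [\tau,2\tau]$ such that the integral of $\mu$ over the set
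$\{\min_j|a_j-t| \leq \sqrt\gamma\}$ is at most $2J\sqrt\gamma/\tau$.
Let $j(x)$ be the smallest $j$ with $a_j(x) \leq t$. If there is none,
put $j(x)=0$, and let $\cS_0=\emptyset$.

If $j(x+y) \neq j(x)$, then either $x$ belongs to the set just
described, or $m(\cA(x+y) \,\triangle\, \cA(x))>\sqrt\gamma$. Applying
\eqref{eq:sat} to $y$ and to $-y$,
\begin{equation} \label{eq:label}
\int_{\{j(x+y) \neq j(x)\}}\min\{\mu(x),\mu(x+y)\}\,dx \leq
\gamma':=(4+2J/\tau)\sqrt\gamma
\end{equation}
for every $y$.

For $1 \leq j \leq J$, let $w_j$ be the restriction of $w$ to
$\{j(x)=j\}$. For $G \in \cS_j$, let $h^j_G$ be the restriction of
$h_G$ to $\bigcup_l\{x \in B_{G,l} : j(x-y_{G,l})=j\}$, and put
$h_G^j=0$ for $G \notin \cS_j$. By \eqref{eq:comp} and
\eqref{eq:broad},
$$
\Big\|h-\sum_j h^j\Big\|^p \leq
Tk\int m\big(\cA(x) \setminus \cS_{j(x)}\big)\mu(x)\,dx \leq 3Tk\tau.
$$
By the choice of $\tau$,
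\begin{equation} \label{eq:rest}
\int\Big|\cT\Big(h-\sum_j h^j\Big)\Big|\,w \leq \delta.
\end{equation}

\noindent{\it Step 4: conclusion.} The families $h^j$ have disjoint
supports, and so do the functions $w_j$. By part 1 of Lemma
\ref{lem:sets} and H\"{o}lder's inequality,
\begin{equation} \label{eq:diag}
\sum_j\int|\cT h^j|\,w_j \leq \frac12\sum_j\|h^j\|\,\|w_j\|_{p'}
\leq \frac12\|h\|.
\end{equation}
Since $p>2$, one has
$a^{1/p}b^{1/p'} \leq \min\{a,b\}^{1/p}(a+b)^{1/p'}$ for $a,b \geq 0$.
Thus \eqref{eq:comp} and \eqref{eq:label} imply that
$$
\|h^j_G\|_{w-w_j} \leq Tk\sup_y\int_{\{j(x+y) \neq j(x)\}}
\mu(x+y)^{1/p}\mu(x)^{1/p'}dx \leq 2Tk(\gamma')^{1/p}.
$$
Apply \eqref{eq:T} with the weight $w-w_j$ and the parameter
$\delta/J$, and choose $\gamma$ so that
$2TkC_{\delta/J}(\gamma')^{1/p} \leq \delta/J$. Then
\begin{equation} \label{eq:off}
\sum_j\int|\cT h^j|\,(w-w_j) \leq 2\delta.
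\end{equation}
Combining \eqref{eq:inner}, \eqref{eq:trunc}, \eqref{eq:hnorm} and
\eqref{eq:rest}--\eqref{eq:off}, for all sufficiently small $\beta$,
$$
\omega(\beta) \leq \frac12\,\omega(\delta^{1-p}Tk\beta)
+C_\delta\beta+7\delta.
$$
Hence $\omega(0+) \leq 14\delta$, and $\delta$ was arbitrary.
\endproof

\section{Applications} \label{sec:appl}
We first return to Question \ref{qu:main}. The point is that the
vertices of a polytope are far apart in the metric of a slightly larger
convex set.

\medskip
\noindent{\bf Proof of Theorem A.} Let $\Omega$ be the open
$\delta$-neighborhood of the convex hull of $A$. For $\xi \in A$, the
closed Euclidean ball $\theta_\xi$ of radius $\delta/2$ about $\xi$ has
$d_\Omega$-diameter at most $\log 3$. Since $\xi$ is a vertex, there is
a unit vector $v$ with $v \cdot (\xi-\xi')>0$ for all the other
$\xi' \in A$. The function $\delta+v \cdot (\xi-z)$ is positive on
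$\Omega$, so $d_\Omega(\xi,\xi') \to \infty$ as $\delta \to 0$. Thus
the balls $\theta_\xi$ form a $2$-regular family when $\delta$ is
small.

Let $\varphi \neq 0$ be a Schwartz function with spectrum in
$\{|\xi| \leq 1/2\}$, and apply Theorem B to the functions
$a_\xi e(\xi \cdot x)\varphi(\delta x)$. With
$f=\sum a_\xi e(\xi \cdot x)$,
$$
\delta^n\int|f(x)|^p|\varphi(\delta x)|^p\,dx \leq
C^p\|\varphi\|_p^p\Big(\sum_\xi|a_\xi|^2\Big)^{p/2}.
$$
As $\delta \to 0$, the left-hand side tends to
$\|\varphi\|_p^p\|f\|_{L_p(\T^n)}^p$.
\endproof

By H\"{o}lder's inequality, Theorem A gives a Khintchine inequality for
the vertices of a lattice polytope.

\begin{Corollary}
There is $c(n)>0$ such that for every finite $A \subset \Z^n$ in convex
position,
$$
\Big\|\sum_{\xi \in A}a_\xi e(\xi \cdot x)\Big\|_{L_1(\T^n)} \geq
c(n)\Big(\sum_{\xi \in A}|a_\xi|^2\Big)^{1/2}.
$$
\end{Corollary}

The set $\{0,1\}^n$ shows that $c(n) \leq (2\sqrt2/\pi)^n$, so the
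dependence on the dimension cannot be avoided.

Points on the graph of a strictly convex function are in convex
position. We thus obtain a periodic Strichartz estimate with no loss of
derivatives, which is uniform in the dispersion relation.

\begin{Corollary}
Let $\Phi:\R^d \to \R$ be strictly convex and integer valued on $\Z^d$.
For $2<p<2+2/d$ and $u \in L_2(\T^d)$,
$$
\Big\|\sum_{k \in \Z^d}\hat u(k)\,e\big(k \cdot x+t\Phi(k)\big)
\Big\|_{L_p(\T^{d+1})} \leq C(d,p)\|u\|_{L_2(\T^d)}.
$$
\end{Corollary}

\subsection{Decoupling for convex hypersurfaces}
\noindent{\bf Proof of Theorem C.} By maximality, the balls of radius
$1/4$ about the chosen points cover the $\delta$-neighborhood of
$\partial K$. By Lemma \ref{lem:metric}, these balls are contained in
the sets $z+\frac12M(z)$, and the latter form a $C(n)$-regular family.
So Theorem B applies.

It remains to locate the pieces. Given $z$, choose $b \in \partial K$
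with $|b-z| \leq \delta$ and an outer unit normal $v$ at $b$. The
function $\ell(y)=2\delta+v \cdot (b-y)$ is positive on $\Omega$, and
$\ell(z) \leq 3\delta$. Hence $\ell \leq 9\delta/2$ on
$z+\frac12M(z)$. A point of this set that lies in $K$ is therefore
within $5\delta/2$ of $\partial K$, and a point outside $K$ is within
$2\delta$ of it.
\endproof

The pieces in Theorem C are essentially as large as flat pieces can be.
Indeed, every subset of the $\delta$-neighborhood of $\partial K$ that
is symmetric about $z$ is contained in $z+M(z)$. For the Euclidean ball
they are comparable to the boxes of Theorem \ref{thm:BD}.

Apart from the induction hypothesis, the restriction $p<2n/(n-1)$
enters the proof only through Corollary \ref{cor:multi}, which makes no
use of convexity. Reaching $2(n+1)/(n-1)$ by this method would require
an estimate for transversal cells that does.

\end{document}
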